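\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Property (T), regular maps, and Poincar\'e duality\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{introthm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\maketitle

\begin{abstract}
We prove that no 3-dimensional Poincar\'e duality group has property (T), removing the hypothesis of residual finiteness from a theorem of Rudd. It follows that no such group is K\"ahler. More generally, an infinite group with property (T) cannot be a subgroup of a $\PD_3$ group, and cannot even be mapped to one by a Lipschitz map with uniformly bounded fibers. The failure of property (T) is always witnessed by a representation weakly contained in the regular representation. We obtain the same results for compact 3-manifolds, using no consequence of geometrization.
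\end{abstract}

Property (T) for a countable group $H$ is the vanishing of $H^1(H;\pi)$ for every unitary representation $\pi$. Groups with this property are called Kazhdan groups, and they are finitely generated \cite{BHV}. Rudd \cite{Rudd} showed that a residually finite $\PD_3$ group is never Kazhdan. We remove the hypothesis of residual finiteness, and show that an infinite Kazhdan group does not fit inside a $\PD_3$ group even in a weak metric sense.

A map between the vertex sets of two connected graphs of bounded degree is \emph{regular} if it is Lipschitz and its fibers have uniformly bounded cardinality \cite{BST}. Inclusions, quasi-isometries and coarse embeddings of finitely generated groups are all regular.

\begin{introthm}\label{main}
Let $G$ be a $\PD_3$ group, or more generally a rational $\PD_3$ group of type $\FP_2$. Then neither $G$ nor any infinite subgroup of $G$ has property (T).

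In fact, every infinite finitely generated group $H$ that admits a regular map to $G$ has a unitary representation $\pi$, weakly contained in the regular representation, whose reduced cohomology $\overline H{}^1(H;\pi)$ is nonzero.
\end{introthm}

As in \cite{Rudd}, there is a consequence for K\"ahler groups.

\begin{cor}\label{kahler}
No rational $\PD_3$ group is K\"ahler. In particular, no $\PD_3$ group is K\"ahler.
\end{cor}

Indeed, suppose that $G$ is both. It is finitely presented, and we may pass to a subgroup of index at most two to make it orientable. Kotschick \cite{Kotschick} proved that a K\"ahler rational $\PD_3$ group has $b_1=0$, so $H^2(G;\R)=0$ by duality. Reznikov \cite{Reznikov} proved that a K\"ahler group with $H^2(G;\R)=0$ has property (T), and this contradicts Theorem \ref{main}. The corollary was previously known for 3-manifold groups \cite{DimcaSuciu}, for groups with $b_1>0$ \cite{Kotschick}, and for residually finite $\PD_3$ groups \cite{Rudd}.

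Asphericity is not needed for Theorem \ref{main}.

\begin{introthm}\label{manifold}
Let $G$ be the fundamental group of a compact 3-manifold or of a 3-dimensional Poincar\'e complex. Then every infinite finitely generated group that admits a regular map to $G$ has a representation as in Theorem \ref{main}. In particular, every Kazhdan subgroup of $G$ is finite.
\end{introthm}

That Kazhdan 3-manifold groups are finite is a theorem of Fujiwara \cite{Fujiwara}, whose proof rests on geometrization. Rudd's proof needs geometrization only for residual finiteness, and ours does not need it at all.

A proof of Cannon's conjecture has recently been announced \cite{OpenAI}. It implies that hyperbolic $\PD_3$ groups are not Kazhdan. Together with a version of Rudd's reduction to the hyperbolic case that avoids finite covers, it should give another route to the statement that $G$ itself is not Kazhdan. Our argument uses neither Cannon's conjecture nor hyperbolicity.

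The proof in \cite{Rudd} applies the $\ell^1$ coboundary expansion theorem of Bader and Sauer \cite{BaderSauer} to a tower of finite covers. We work instead with $\ell^2$ cochains on one infinite complex. Say that an infinite 2-complex of bounded geometry has a \emph{spectral gap} if its Laplacian on $\ell^2$ 1-cochains is invertible. Every infinite Kazhdan group has a Cayley complex of this kind. Our main tool is the following rounding theorem, which takes the place of the passage from real to integral coefficients in \cite{BaderSauer}.

\begin{introthm}\label{rounding}
Let $Y$ be a complex with a spectral gap. There is a constant $C$ with the following property. If an integral 1-cochain $\theta$ differs from a real $\ell^2$ cochain $\alpha$ by a coboundary, then it differs by a coboundary from a finitely supported integral cochain $m$ with $\norm{m}_2\le C\norm{\alpha}_2$.
\end{introthm}

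We combine a weighted form of Theorem \ref{rounding} with Poincar\'e duality to prove the following purely geometric statement, from which Theorem \ref{main} follows.

\begin{introthm}\label{nomap}
A complex with a spectral gap admits no regular map to a rational $\PD_3$ group of type $\FP_2$.
\end{introthm}

The idea is easiest to see for the identity map of a $\PD_3$ group. Given a spectral gap, a geodesic line bounds a real 2-chain that decays exponentially away from the line. Rounding replaces this chain by an integral one that still decays, and so is supported within a bounded distance of the line. But a geodesic line does not bound in any such neighborhood. This case of Theorem \ref{nomap} is the zero-in-the-spectrum conjecture for $\PD_3$ groups; for 3-manifold groups that conjecture was known through geometrization \cite{Lott}.

The use of duality to turn expansion into small fillings, and of a geodesic to obstruct them, follows \cite{Rudd}. Linking with a line also drives the argument of Gromov and Lawson on scalar curvature in dimension three \cite{GromovLawson}. Theorem \ref{rounding} is proved with circle-valued functions; circle-valued cohomology was used earlier by Jiang \cite{Jiang} to study $H^2(H;\Z H)$ for Kazhdan groups. Theorem \ref{nomap} is a 3-dimensional analogue of the theorem of Benjamini and Schramm \cite{BenjaminiSchramm} that a transient graph with a regular map to a bounded degree planar graph carries a nonconstant harmonic function of finite energy.

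For subgroups, dimension three is optimal. There are finite aspherical 2-complexes with infinite Kazhdan fundamental group \cite{BallmannSwiatkowski}. Thickening one to a 4-manifold and applying the reflection trick \cite[Chapter 11]{Davis} embeds its fundamental group in a $\PD_4$ group. Nor can duality be weakened to the existence of a fundamental class: Manning and Ruffoni \cite{ManningRuffoni} constructed closed aspherical 3-pseudomanifolds whose fundamental groups have infinite Kazhdan subgroups.

We leave two questions open. The first is whether a $\PD_4$ group can itself be Kazhdan; torsion free uniform lattices in $\mathrm{SL}_3\R$ are examples in dimension five. The second is whether every $\PD_3$ group has the Haagerup property. This would require representations other than those of Theorem \ref{main}, since their cocycles are bounded on the center of any nonamenable finitely generated group.

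\section{Integral expansion and property (T)}

In this section we produce a spectral gap from property (T), prove Theorem \ref{rounding}, and record the form of Poincar\'e duality that we need.

\subsection{Spectral gap and expansion}

A \emph{complex} will mean a connected CW complex of dimension at most two with oriented cells, in which 2-cells are attached along edge paths of uniformly bounded length and each vertex lies in a uniformly bounded number of cells. It need not be simply connected. A \emph{Cayley complex} of a group is obtained from the Cayley graph of a finite generating set by attaching 2-cells along the orbits of finitely many relations. These relations need not present the group.

We choose a base vertex in the closure of every cell, equivariantly for a Cayley complex. Distances between cells are measured between their base vertices, using the path metric of the 1-skeleton.

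Chains and cochains are both regarded as functions on the set of cells. They may have infinite support, and we call them \emph{finite} when they do not. The boundary $\partial$ and coboundary $d$ are given by locally finite sums, and are transposes of each other for the pairing $\pair{\xi}{\eta}=\sum_\sigma\xi(\sigma)\eta(\sigma)$. For 1-cochains we write $\xi\equiv\eta$ if $\xi-\eta$ is exact, that is, equal to $df$ for some function $f$ on the vertices. A 1-cochain is exact if and only if it vanishes on all finite 1-cycles.

The Laplacian on 1-cochains is $\Delta=d\partial+\partial d$. A complex has a \emph{spectral gap} if it is infinite and $\Delta$ is invertible on $\ell^2$. The next lemma is a standard ultrapower argument; compare \cite{Shalom,BaderSauer}.

\begin{lem}\label{gap}
Let $H$ be an infinite finitely generated group. If no Cayley complex of $H$ has a spectral gap, then $\overline H{}^1(H;\pi)\neq0$ for some unitary representation $\pi$ weakly contained in the regular representation.
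\end{lem}

\begin{proof}
Fix a finite generating set $S$, and list the nonempty words $r_1,r_2,\dots$ that represent the identity. Let $Y_n$ be the Cayley complex with relations $r_1,\dots,r_n$, and let $\pi_0$ be the right regular representation.

An $\ell^2$ 1-cochain is a tuple $\xi=(\xi_s)\in\ell^2(H)^S$. It extends to a $\pi_0$-cocycle $b_\xi$ on the free group on $S$. The restriction of $d\xi$ to the orbit of 2-cells labeled $r_j$ is $b_\xi(r_j)$, and $\partial\xi=\sum_s(\pi_0(s)^{-1}-1)\xi_s$. The operator $\Delta$ is positive and is not invertible on $Y_n$, so there is a unit vector $\xi^n$ with
\[
\norm{\partial\xi^n}_2^2+\sum_{j\le n}\norm{b_{\xi^n}(r_j)}_2^2<1/n .
\]

Let $\pi$ be an ultrapower of $\pi_0$ along a nonprincipal ultrafilter on $\mathbb N$. Its diagonal matrix coefficients are pointwise limits of those of $\pi_0$, so it is weakly contained in $\pi_0$. The sequence $(\xi^n)$ defines a tuple $(\xi_s)$ of norm one in the ultrapower. The associated cocycle vanishes on every $r_j$, and therefore descends to $H$. Since $\sum_s(\pi(s)^{-1}-1)\xi_s=0$, the tuple is orthogonal to every coboundary $(\pi(s)v-v)_s$. So it is not a limit of coboundaries.
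\end{proof}

For the rest of this subsection, $Y$ is a complex with a spectral gap. The letter $C$ denotes constants that depend only on $Y$. For a vertex $y$ and $t\in\R$, set
\[
\norm{\xi}_{y,t}^2=\sum_\sigma|\xi(\sigma)|^2e^{2t\dist(y,\sigma)}.
\]
Let $E_t$ be the space of real or complex cochains, of any given degree, for which this norm is finite. The space does not depend on $y$, and $E_0=\ell^2$. The following estimate is the method of Combes and Thomas \cite{CombesThomas}.

\begin{lem}\label{weights}
There is $a>0$ such that, for $|t|\le a$, the operator $\Delta$ is invertible on $E_t$, and $d$, $\partial$ and $\Delta^{-1}$ have norm at most $C$ with respect to $\norm{\cdot}_{y,t}$ for every vertex $y$.
\end{lem}

\begin{proof}
Multiplication by $w=e^{t\dist(y,\cdot)}$ is an isometry from $(E_t,\norm{\cdot}_{y,t})$ to $\ell^2$. The matrices of $d$, $\partial$ and $\Delta$ have bounded entries and boundedly many nonzero entries in each row and column. Their nonzero entries involve only pairs of cells at distance at most some constant $\kappa$. Conjugation by $w$ multiplies each such entry by a number between $e^{-\kappa|t|}$ and $e^{\kappa|t|}$.

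For $|t|\le1$, the Schur test therefore bounds $wdw^{-1}$ and $w\partial w^{-1}$ on $\ell^2$, and gives $\norm{w\Delta w^{-1}-\Delta}\le C(e^{\kappa|t|}-1)$. Choose $a\le 1$ so that this is at most $\frac12\norm{\Delta^{-1}}^{-1}$ for $|t|\le a$. The Neumann series then inverts $w\Delta w^{-1}$, and the inverse has norm at most $2\norm{\Delta^{-1}}$.
\end{proof}

Fix this $a$, and abbreviate $\norm{\cdot}_{y,-a}$ to $\norm{\cdot}_y$. We have $E_a\subset\ell^2\subset E_{-a}$, and the inverses of $\Delta$ on these spaces agree because $\Delta$ is injective on the largest. The pairing between $E_{-a}$ and $E_a$ converges absolutely. With respect to it, $d$ and $\partial$ are adjoint, and $\Delta$ and $\Delta^{-1}$ are symmetric.

The operator $\Delta$ commutes with $d\partial$ and $\partial d$, and hence so does $\Delta^{-1}$. For $\xi\in E_t$ of degree one and $|t|\le a$, it follows that
\begin{equation}\label{hodge}
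d\xi=0\ \Longrightarrow\ \xi=d(\partial\Delta^{-1}\xi),
\qquad\qquad
\partial\xi=0\ \Longrightarrow\ \xi=\partial(d\Delta^{-1}\xi).
\end{equation}

\begin{lem}\label{functions}
Let $f$ be a function on the vertices of $Y$.
\begin{enumerate}
\item[(a)] If $df\in\ell^2$, there is a unique constant $c$ with $f-c\in\ell^2$, and $\norm{f-c}_2\le C\norm{df}_2$.
\item[(b)] For each $N$ there is $N'$, independent of $f$, with the following property. If $df$ is supported on at most $N$ edges, then $f$ is constant outside a set of at most $N'$ vertices, all lying within distance $N'$ of $\supp df$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{hodge}, the function $f-\partial\Delta^{-1}df$ is constant. This proves (a), since $Y$ is infinite.

For (b), delete the edges of $\supp df$ from the 1-skeleton. At most $N+1$ components remain, and $f$ is constant on each. By (a), it equals $c$ on every infinite component. If $U$ is a finite component, then (a) applied to $1_U$ gives $|U|\le C^2\norm{d1_U}_2^2\le C^2N$. Moreover $U$ is connected and contains an endpoint of a deleted edge. The union of the finite components is the required set.
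\end{proof}

We now prove the rounding theorem. Theorem \ref{rounding} is the case $t=0$, since an integral cochain in $\ell^2$ is finite.

\begin{thm}\label{round}
Let $|t|\le a$. Suppose that $\theta$ is an integral 1-cochain and that $\theta\equiv\alpha$ for a real cochain $\alpha\in E_t$. Then there is an integral cochain $m\equiv\theta$ such that $\norm{m}_{y,t}\le C\norm{\alpha}_{y,t}$ for every vertex $y$.
\end{thm}

\begin{proof}
Write $\theta-\alpha=dg$ with $g$ real, and set $u=\exp(2\pi i g)$. Since $\theta$ is integral, every edge $e$ satisfies
\[
|du(e)|=|\exp(2\pi i\,dg(e))-1|=|\exp(-2\pi i\,\alpha(e))-1|\le2\pi|\alpha(e)|.
\]
So $du$ is a closed cochain in $E_t$. Put $f=\partial\Delta^{-1}du$. By Lemma \ref{weights} and \eqref{hodge}, we have $\norm{f}_{y,t}\le C\norm{\alpha}_{y,t}$ for all $y$, and $u-f$ is a constant $c\in\mathbb C$.

Adding a constant to $g$ multiplies $u$, $f$ and $c$ by a unit complex number, so we may assume that $c$ is real and nonnegative. Then no point of the unit circle is closer to $c$ than $1$ is. At every vertex we therefore have
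\[
|u-1|\le|u-c|+|c-1|\le2|u-c|=2|f|.
\]
Write $g=n+s$, where $n$ is integer valued and $|s|\le1/2$. Then $4|s|\le 2\sin(\pi|s|)=|u-1|$, so $|s|\le|f|/2$. The cochain
\[
m=\theta-dn=\alpha+ds
\]
is integral by the first expression and satisfies the required bound by the second.
\end{proof}

To apply Theorem \ref{round} we need a way to find $\alpha$. For a finite 1-cycle $\lambda$ in $Y$, set
\[
A_\lambda=d\Delta^{-1}\lambda\in E_a .
\]
By \eqref{hodge}, this is a decaying 2-chain with $\partial A_\lambda=\lambda$. Call a real 1-cochain $\theta$ \emph{tame} if $d\theta\in E_{-a}$ and Stokes' formula holds for these fillings:
\[
\pair{\theta}{\lambda}=\pair{d\theta}{A_\lambda}\qquad\text{for every finite 1-cycle }\lambda .
\]
The tame cochains form a vector space. By adjointness, every real 1-cochain in $E_{-a}$ is tame.

\begin{prop}\label{expansion}
If $\theta$ is integral and tame, then there is an integral cochain $m\equiv\theta$ with $\norm{m}_y\le C\norm{d\theta}_y$ for every vertex $y$.
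\end{prop}

\begin{proof}
Let $\alpha=\Delta^{-1}\partial d\theta$, so that $\norm{\alpha}_y\le C\norm{d\theta}_y$. For every finite 1-cycle $\lambda$ we have $\pair{\alpha}{\lambda}=\pair{d\theta}{A_\lambda}=\pair{\theta}{\lambda}$. Thus $\theta\equiv\alpha$, and Theorem \ref{round} applies with $t=-a$.
\end{proof}

\subsection{Poincar\'e duality}\label{sec:duality}

A group $G$ is a \emph{$\PD_3$ group} if the trivial module $\Z$ has a finite resolution by finitely generated projective $\Z G$-modules, $H^i(G;\Z G)=0$ for $i\ne3$, and $H^3(G;\Z G)\cong\Z$. It is a \emph{rational $\PD_3$ group} if the same holds with $\Q$ in place of $\Z$, with $G$ acting on $H^3(G;\Q G)\cong\Q$ by signs. It is \emph{orientable} if this action is trivial, which is always the case for a subgroup of index at most two. Type $\FP_2$ will always be meant over $\Z$. Every $\PD_3$ group is a rational $\PD_3$ group of type $\FP_2$.

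Let $G$ be an orientable rational $\PD_3$ group of type $\FP_2$. The $\FP_2$ condition provides a Cayley complex $X$ with $H_1(X;\Z)=0$, whose vertex set we identify with $G$. In particular every closed 1-cochain on $X$ is exact. The vanishing of $H^0(G;\Q G)$ and $H^1(G;\Q G)$ says that $G$ is infinite and one-ended. Thus a function on $G$ whose coboundary is finite is constant outside a finite set.

An equivariant linear map between spaces of finite chains or cochains on $X$ is determined by finitely many finite chains. It therefore has bounded matrix entries and enlarges supports by a bounded distance, so it extends to infinite chains and is bounded on $\ell^2$ and $\ell^\infty$.

The next lemma contains all that we use about duality. Its last assertion says that every vertex is enclosed by 2-cycles lying arbitrarily far away.

\begin{lem}\label{duality}
There are equivariant homomorphisms
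\[
P\colon C_1(X;\Z)\to C^2_c(X;\Z),\qquad P\colon C_2(X;\Z)\to C^1_c(X;\Z)
\]
from finite chains to finite cochains, such that $dP=P\partial$ on 2-chains. They can be chosen so that, for every $R$, there are a finite rational 2-cycle $c$ supported at distance greater than $R$ from $1\in G$, and a finitely supported function $f$ on $G$, with
\[
Pc=df\qquad\text{and}\qquad f(1)=1 .
\]
\end{lem}

\begin{proof}
Let $F_i=C_i(X;\Q)$ for $i\le2$, and let $F_3$ be the kernel of $\partial\colon F_2\to F_1$. The group $G$ is of type $\FP$ and cohomological dimension three over $\Q$, so $F_3$ is finitely generated and projective; see \cite[Chapter VIII]{Brown}. Put $F^i=\hom_{\Q G}(F_i,\Q G)$, regarded as a left module. For $i\le2$ this is the module of finite rational $i$-cochains. By hypothesis,
\[
0\to F^0\to F^1\to F^2\to F^3\to\Q\to0
\]
is a second projective resolution of the trivial module. So there are equivariant chain maps $P\colon F_i\to F^{3-i}$ and $P'\colon F^{3-i}\to F_i$, and an equivariant homotopy $h\colon F^i\to F^{i-1}$, with $PP'=1+dh+hd$. After multiplying $P$ and dividing $P'$ by a suitable positive integer, we may assume that $P$ is integral on 1-chains and 2-chains.

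Let $b$ be the indicator function of a ball centered at $1$. Set $c=P'(db)$ and $f=b+h(db)$. Then $\partial c=0$ and $Pc=db+dh(db)=df$. Both $c$ and $h(db)$ are supported within a fixed distance of $\supp db$, so a sufficiently large ball gives the result.
\end{proof}

The transpose of $P$ takes a 2-chain $c$ to the 1-cochain $P^tc$ defined by $P^tc(e)=\pair{Pe}{c}$. If $c$ is a 2-cycle, finite or not, then $P^tc$ is exact, because for every 2-cell $\sigma$ we have
\begin{equation}\label{transpose}
\pair{P^tc}{\partial\sigma}=\pair{P\partial\sigma}{c}=\pair{dP\sigma}{c}=\pair{P\sigma}{\partial c}=0 .
\end{equation}

By a \emph{line} in $X$ we mean a bi-infinite edge path consisting of a reversed geodesic ray, a finite path, and a geodesic ray, in that order. We also regard a line as an infinite integral 1-cycle.

\begin{lem}\label{linking}
For every line $\gamma$ there is an integral 1-cochain $\theta_\gamma$ on $X$ with $d\theta_\gamma=P\gamma$.
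\end{lem}

\begin{proof}
Let $c$ be a finite 2-cycle. Then $P^tc=df$ is finite, so $f$ is constant outside a finite set. Hence $\pair{P\gamma}{c}=\pair{df}{\gamma}=0$. Since $H_1(X;\Z)=0$, the formula $\partial D\mapsto\pair{P\gamma}{D}$ therefore defines a homomorphism from the finite integral 1-cycles to $\Z$. These cycles form a direct summand of $C_1(X;\Z)$, and any extension of the homomorphism will do.
\end{proof}

One should think of the value of $\theta_\gamma$ on a loop as the linking number of that loop with $\gamma$.

\section{Lines and expansion}

In this section we prove Theorem \ref{nomap}. A subgroup of finite index is quasi-isometric to the whole group, so we may assume that $G$ is orientable. Let $X$ and $P$ be as in Section \ref{sec:duality}. Suppose, for a contradiction, that $Y$ is a complex with a spectral gap and that $\varphi$ is a map from the vertices of $Y$ to $G$ which is $k$-Lipschitz and at most $k$-to-one. Constants may now depend on $X$, $P$, $Y$ and $\varphi$. For a cell $\sigma$ of $Y$, we write $\varphi(\sigma)$ for the image of its base vertex.

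Extend $\varphi$ to an integral chain map $\varphi_*$ as follows. Send each edge to a geodesic between the images of its endpoints. The boundaries of the 2-cells of $Y$ then go to loops of bounded length in $X$. These loops fall into finitely many $G$-orbits, and we fill them by translates of finitely many finite integral 2-chains.

The chain $\varphi_*\sigma$ has bounded $\ell^1$ norm and is supported within a bounded distance of $\varphi(\sigma)$. Since $\varphi$ has bounded fibers, each cell of $X$ occurs in $\varphi_*\sigma$ for boundedly many $\sigma$. So $\varphi_*$ and its transpose $\varphi^*$ extend to infinite chains and cochains, commute with $\partial$ and $d$ respectively, and are bounded on $\ell^2$ and $\ell^\infty$.

\subsection{Expansion to localization}

We first show that linking with a line can be computed, on $Y$, by a cochain supported near that line. For $Z\subset G$, let $Y(Z,r)$ be the set of cells $\sigma$ of $Y$ with $\dist(\varphi(\sigma),Z)\le r$. Geodesics are useful because these sets grow only linearly.

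\begin{lem}\label{thin}
For each $r$ there is a bounded function $\e_r\colon[0,\infty)\to[0,\infty)$, tending to zero at infinity, such that
\[
\norm{1_{Y(Z,r)}}_y\le\e_r\big(\dist(\varphi(y),Z)\big)
\]
for every vertex $y$ of $Y$ and every nonempty set $Z$ of vertices lying on one geodesic segment, ray or bi-infinite geodesic in $X$.
\end{lem}

\begin{proof}
A cell of $Y(Z,r)$ at distance $n$ from $y$ maps within distance $r$ of a point of $Z$ in the ball of radius $kn+r$ about $\varphi(y)$. This ball contains at most $2(kn+r)+1$ points of $Z$. So there are at most $K(n+1)$ such cells, where $K$ is independent of $y$, $Z$ and $n$. There are none unless $kn+r\ge\dist(\varphi(y),Z)$. We may therefore take $\e_r(s)^2$ to be the sum of $K(n+1)e^{-2an}$ over the integers $n\geq0$ with $kn+r\ge s$.
\end{proof}

\begin{lem}\label{tame}
For every line $\gamma$ in $X$, the cochain $\varphi^*\theta_\gamma$ is tame.
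\end{lem}

\begin{proof}
Let $\gamma_n$ be the finite subpath from $\gamma(-n)$ to $\gamma(n)$. The cochains $\varphi^*P\gamma_n$ are uniformly bounded, are supported in $Y(\gamma,r)$ for a fixed $r$, and converge pointwise to $\varphi^*P\gamma=d\varphi^*\theta_\gamma$. A line is a finite union of geodesics, so $1_{Y(\gamma,r)}\in E_{-a}$ by Lemma \ref{thin}. Hence $d\varphi^*\theta_\gamma\in E_{-a}$, and by dominated convergence $\varphi^*P\gamma_n\to\varphi^*P\gamma$ in $E_{-a}$.

Let $\lambda$ be a finite 1-cycle in $Y$, and choose a finite 2-chain $D$ in $X$ with $\partial D=\varphi_*\lambda$. Then $c=D-\varphi_*A_\lambda$ is an $\ell^2$ 2-cycle in $X$. By \eqref{transpose}, $P^tc=df$ for some function $f$ on $G$. We compute
\begin{align*}
\pair{\varphi^*\theta_\gamma}{\lambda}-\pair{d\varphi^*\theta_\gamma}{A_\lambda}
&=\pair{P\gamma}{D}-\pair{\varphi^*P\gamma}{A_\lambda}\\
&=\lim_{n\to\infty}\pair{P\gamma_n}{c}
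=\lim_{n\to\infty}\big(f(\gamma(n))-f(\gamma(-n))\big).
\end{align*}
It suffices to show that $f$ tends to a constant at infinity.

The cochain $df$ lies in $\ell^2$. Since $D$ is finite, there is $r'$ such that both endpoints of every edge in $\supp df$ lie in the $r'$-neighborhood $V\subset G$ of the image of $\varphi$. The set $V$ is infinite, as $Y$ is infinite and $\varphi$ has finite fibers.

We have $d(f\circ\varphi)=\varphi^*df\in\ell^2$. By Lemma \ref{functions}(a), we may subtract a constant from $f$ so that $f\circ\varphi\in\ell^2$. Then $f$ tends to zero at infinity along the image of $\varphi$. Because $df$ tends to zero at infinity, $f$ also tends to zero at infinity along $V$.

Now fix $\delta>0$ and let $W=\{x\in G:|f(x)|\ge\delta\}$, so that $W\cap V$ is finite. An edge with exactly one endpoint in $W$ belongs to $\supp df$, and thus has an endpoint in $W\cap V$. There are only finitely many such edges. As $G$ is one-ended, $W$ is finite or cofinite. It meets the infinite set $V$ in a finite set, so it is finite. Hence $f$ tends to zero at infinity.
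\end{proof}

Let $(\xi_j)$ be a family of cochains on $Y$ and $(Z_j)$ a family of subsets of $G$. We say that $\xi_j$ is \emph{carried near} $Z_j$ if there are constants $K$ and $r$, independent of $j$, such that $|\xi_j|\le K\cdot1_{Y(Z_j,r)}$. In that case $d\xi_j$ is also carried near $Z_j$. If each $Z_j$ is a single vertex, the supports of the $\xi_j$ have uniformly bounded cardinality.

\begin{prop}\label{local}
Let $(\theta_j)$ be a family of tame integral 1-cochains on $Y$. Suppose that $d\theta_j$ is carried near $Z_j$, where each $Z_j$ is a nonempty set of vertices lying on one geodesic. Then there are integral cochains $m_j\equiv\theta_j$ such that $m_j$ is carried near $Z_j$.
\end{prop}

\begin{proof}
Take $m_j$ from Proposition \ref{expansion}. If $e$ is an edge of $Y$ with base vertex $y$, then Lemma \ref{thin} gives
\[
|m_j(e)|\le\norm{m_j}_y\le C\norm{d\theta_j}_y\le CK\,\e_r\big(\dist(\varphi(e),Z_j)\big).
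\]
The right side is uniformly bounded. It is less than one when $\dist(\varphi(e),Z_j)$ exceeds some constant independent of $j$, and then the integer $m_j(e)$ is zero.
\end{proof}

\subsection{Localization to nonexistence}

We now use Proposition \ref{local} twice, first for geodesics and then for single vertices. The outcome is a chain homotopy from $\varphi^*P$ to zero that moves supports by a bounded distance.

\begin{lem}\label{edges}
There is a family of integral 1-cochains $m_e$ on $Y$, indexed by the edges $e$ of $X$, with $m_e$ carried near the base vertex of $e$, such that the linear map $M\colon e\mapsto m_e$ satisfies
\[
\varphi^*P\sigma\equiv M\partial\sigma\qquad\text{for every 2-cell $\sigma$ of $X$.}
\]
\end{lem}

\begin{proof}
The Cayley graph of the infinite group $G$ contains a bi-infinite geodesic through $1$. For $x\in G$, let $L_x$ be its translate by $x$. As a chain, $L_x=\rho_x-\rho'_x$, where $\rho_x$ and $\rho'_x$ are the two halves of $L_x$, oriented away from $x$.

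By Lemma \ref{tame}, the integral cochain $\varphi^*\theta_{L_x}$ is tame. Its coboundary $\varphi^*PL_x$ is carried near $L_x$. Proposition \ref{local} gives integral cochains $\mu_x\equiv\varphi^*\theta_{L_x}$ carried near $L_x$, and these satisfy
\[
d\mu_x=\varphi^*P\rho_x-\varphi^*P\rho'_x .
\]
Write $\mu_x=n_x-n'_x$, where $n_x$ is the restriction of $\mu_x$ to those edges whose images are at least as close to $\rho_x$ as to $\rho'_x$. Then $n_x$ is carried near $\rho_x$, and $n'_x$ is carried near $\rho'_x$. The 2-cochain
\[
w_x=\varphi^*P\rho_x-dn_x=\varphi^*P\rho'_x-dn'_x
\]
is thus carried near both rays. Since $L_x$ is a geodesic, a point within distance $r$ of both rays is within distance $2r$ of $x$. So $w_x$ is carried near $x$.

Next let $e$ be an edge of $X$, oriented from $e^-$ to $e^+$. Consider the line $\gamma_e=-\rho_{e^-}+e+\rho_{e^+}$ and the integral cochain
\[
\eta_e=\varphi^*\theta_{\gamma_e}+n_{e^-}-n_{e^+}.
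\]
The first term is tame by Lemma \ref{tame}. The other two lie in $E_{-a}$ by Lemma \ref{thin}, so $\eta_e$ is tame. Its coboundary is
\[
d\eta_e=\varphi^*Pe+w_{e^+}-w_{e^-},
\]
which is carried near the base vertex of $e$. Proposition \ref{local} gives integral cochains $m_e\equiv\eta_e$ carried near that vertex.

Finally, let $\sigma$ be a 2-cell of $X$, and write $\partial\sigma=\sum_e c_e\,e$. Because this is a cycle, the terms indexed by vertices cancel in the following sums:
\[
\sum_e c_e\gamma_e=\partial\sigma,\qquad\qquad\sum_e c_e\eta_e=\varphi^*\sum_e c_e\theta_{\gamma_e}.
\]
By the first identity, $\sum_e c_e\theta_{\gamma_e}$ has coboundary $P\partial\sigma=dP\sigma$. Closed 1-cochains on $X$ are exact, so $\sum_e c_e\theta_{\gamma_e}\equiv P\sigma$. The second identity now gives $M\partial\sigma\equiv\sum_e c_e\eta_e\equiv\varphi^*P\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomap}]
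For each 2-cell $\sigma$ of $X$, the cochain $\varphi^*P\sigma-M\partial\sigma$ is exact by Lemma \ref{edges}. It is carried near the base vertex of $\sigma$, so its support has uniformly bounded cardinality. By Lemma \ref{functions}(b), it equals $db_\sigma$ for a finitely supported function $b_\sigma$ whose support lies within a uniform distance of its own. Consequently there is a constant $R$, independent of $\sigma$, such that
\[
b_\sigma(y)=0\qquad\text{whenever }\dist(\varphi(y),\sigma)>R .
\]
Extend $\sigma\mapsto b_\sigma$ to a linear map $B$ on finite 2-chains. Then $\varphi^*Pc=M\partial c+dBc$ for every finite 2-chain $c$.

Fix a vertex $y$ of $Y$. By Lemma \ref{duality} and equivariance, there are a finite 2-cycle $c$ supported at distance greater than $R$ from $\varphi(y)$, and a finitely supported function $f$ on $G$, with $Pc=df$ and $f(\varphi(y))=1$. Then
\[
d(f\circ\varphi)=\varphi^*Pc=dBc .
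\]
Both $f\circ\varphi$ and $Bc$ are finitely supported, and $Y$ is connected and infinite, so $f\circ\varphi=Bc$. At $y$, the left side is $1$ and the right side is $0$. This contradiction shows that $\varphi$ does not exist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be an infinite finitely generated group with a regular map to $G$. By Theorem \ref{nomap}, no Cayley complex of $H$ has a spectral gap. Lemma \ref{gap} then provides the representation $\pi$, and in particular $H$ is not Kazhdan. An infinite Kazhdan subgroup of $G$ would be finitely generated, and its inclusion would be regular, so there is no such subgroup. This includes $G$ itself, which is infinite.
\end{proof}

\section{Fundamental groups of 3-manifolds and (T)}

To drop asphericity, we show that a regular map from a complex with a spectral gap to a free product can be pushed into one of the factors.

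\begin{lem}\label{freeproduct}
Let $A$ and $B$ be finitely generated groups, and let $Y$ be a complex with a spectral gap. If $Y$ admits a regular map to $A*B$, then it admits a regular map to $A$ or to $B$.
\end{lem}

\begin{proof}
Give $G=A*B$ the union of finite generating sets of the factors, and let $\varphi$ be a $k$-Lipschitz, at most $k$-to-one map from the vertices of $Y$ to $G$. The Bass--Serre tree $T$ has edge set $G$, with the edge $g$ joining the vertices $gA$ and $gB$. The two sides of $g$ in $T$ partition $G\setminus\{g\}$ into two sets, and every path in the Cayley graph from one to the other passes through $g$.

If an edge of $Y$ has exactly one endpoint in the preimage of a given side of $g$, then its endpoints map within distance $k$ of $g$. The number of such edges is bounded independently of $g$. Apply Lemma \ref{functions}(b) to the indicator function of this preimage. We obtain a constant $N'$ such that the preimage of each side of each edge either has at most $N'$ elements or is cofinite. The preimages of the two sides of $g$ are disjoint and have cofinite union, so exactly one is cofinite. Orient $g$ toward that side, and call the other side \emph{small}.

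Along an infinite directed path in $T$, the small sides would increase and exhaust $G$. This would force $Y$ to have at most $N'$ vertices. So following the orientations leads to a vertex of $T$ at which every edge points inward. After translating $\varphi$ and possibly exchanging the factors, we may assume that this vertex is $A$.

The edges of $T$ at this vertex are the elements $g\in A$. Define $p\colon G\to A$ by sending each such $g$, together with its small side, to $g$. The map $p$ is 1-Lipschitz, and $p\circ\varphi$ is at most $(N'+k)$-to-one. Thus $p\circ\varphi$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
By Lemma \ref{gap}, it suffices to show that no complex with a spectral gap admits a regular map to $G$. The fundamental group of a compact 3-manifold with nonempty boundary is a retract, and hence a subgroup, of the fundamental group of its double. A closed 3-manifold is a Poincar\'e complex. So we may assume that $G$ is the fundamental group of a 3-dimensional Poincar\'e complex.

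Crisp \cite{Crisp} proved that such a complex has a finite cover homotopy equivalent to a connected sum of aspherical Poincar\'e complexes and copies of $S^1\times S^2$. Hence $G$ is quasi-isometric to a free product of finitely many $\PD_3$ groups and copies of $\Z$. If there are no factors, then $G$ is finite and there is nothing to prove. Otherwise, repeated use of Lemma \ref{freeproduct} turns a regular map to $G$ into a regular map to a $\PD_3$ group or to $\Z$. Since $\Z$ is a subgroup of the $\PD_3$ group $\Z^3$, both cases contradict Theorem \ref{nomap}.
\end{proof}

\end{document}
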